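\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spn}{span}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cl}{\overline{\mathcal{O}}}
\newcommand{\Ab}{\bar{A}}
\newcommand{\Ib}{\bar{I}}
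\newcommand{\bA}{\mathbf{A}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\gHom}{\overline{\Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}

\title[Twisted traces and character sheaves]{On twisted traces, the
Springer correspondence, and character sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex semisimple group. We construct character sheaves
on $G$ by explicit generators and relations, as $\cD$-modules of twisted
traces on quantized covers of nilpotent orbits. The sheaf with label
$(x,\sigma)$ is obtained by twisting by the deck transformation $x$ and
taking a $\sigma$-isotypic part. The construction applies to every
nilpotent orbit, and it produces all unipotent character sheaves outside
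four families in types $E_7$ and $E_8$. We also prove a fixed point
formula for the germs of these $\cD$-modules at all semisimple elements.
At the identity, it relates the labels to the Springer correspondence on
the whole of a two-sided cell, and on a special piece it gives a
geometric form of the compatibility found by Achar and Sage.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple algebraic group over $\C$,
with Weyl group $W$. Lusztig \cite{Lbook,LCS} divided the unipotent
character sheaves of $G$ into families, one for each special nilpotent
orbit $\Orb$. He labelled the members of a family by pairs $(x,\sigma)$,
where $x$ lies in a quotient $\Ab(\Orb)$ of $\pi_1(\Orb)$ and $\sigma$
is an irreducible representation of its centralizer. Extending
\cite{Lnotes}, Achar and Sage \cite{AS} checked type by type that these
labels reproduce the Springer correspondence on the special piece of
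$\Orb$, and they asked whether character sheaves could supply a
geometric reason. The difficulty is that $x$ is a symmetry of a cover of
$\Orb$, and this cover plays no role in the definition of a character
sheaf.

In this paper we build the character sheaves out of the cover. Let $X$
be the affinization of a cover of a nilpotent orbit, let $\Gamma$ be its
deck group, and let $\cA$ be a suitable quantization of $\C[X]$. For
$x\in\Gamma$, the spaces
\[
\cA/\spn\{ab-b\cdot gx(a)\},\qquad g\in G,
\]
whose duals are spaces of twisted traces, are the fibres of a
$\cD$-module on $G$. Our main result says that each isotypic part of
this module under the centralizer of $x$ is a single character sheaf,
up to constituents with smaller associated variety, and that each member
of a family arises exactly once. It also says that the germ of this
module at a semisimple element $s$ is governed by the fixed points of
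$sx$ on $X$. Cuspidal sheaves need no separate treatment. For instance,
all $39$ members of the largest unipotent family of $E_8$ come from one
algebra with an action of $S_5$. Taking $s=1$, we find that $x$ has a
fixed point over the Springer support of \emph{any} representation of
$W$ labelled $(x,\sigma)$. Over a special piece, the Springer local
systems are read off from the fixed loci.

The abstract classification is known. Besides Lusztig's proof, there is
that of Bezrukavnikov, Finkelberg and Ostrik \cite{BFO} through Drinfeld
centres of categories of Harish-Chandra bimodules, which is the work
closest to ours. See also \cite{BN}, and \cite{Lres} for a
parametrization by restriction to conjugacy classes. What we add is the
presentation of the individual sheaves and the fixed point formula. For
the regular orbit and $\Gamma=1$, our module is the group version of the
Harish-Chandra system of \cite{HK}. Twisted traces are studied in
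\cite{ESt}, and a $\cD$-module of them on a torus appears in \cite{KMP}.
The classical limit that we compute is a twisted form of the Poisson
trace $\cD$-module of \cite{ES}. Our quantizations come from
\cite{Lo2,LMM}.

The main theorem, Theorem~\ref{thm:main}, has a proof independent of
type. Its applications use results whose proofs are case by case, among
them the existence of the quantizations and the smoothness of the cover
over a special piece \cite{KP,FJLS,JLSY}. Four unipotent families are not
reached. Our labels are defined by the construction, and we do not
compare them entry by entry with Lusztig's tables.

The results are stated in Section~\ref{sect:back}. In
Section~\ref{sect:outline} they are reduced to five propositions, which
are proved in Sections~\ref{sect:bimod}--\ref{sect:exist}.

\section{Background and definitions}
\label{sect:back}

\subsection{Harish-Chandra bimodules and character sheaves}
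\label{sect:hc}

Let $U=U(\fg)$. A \emph{Harish-Chandra bimodule} is a finitely generated
$U$-bimodule on which both the adjoint action of $\fg$ and the centre of
$U$ are locally finite. Such a bimodule $B$ has finite length. Its
associated variety $\Var(B)\subset\fg^*$ is that of its left annihilator
and also that of its right annihilator. A union of Harish-Chandra
bimodules is called \emph{admissible}, and its variety is the union of
their varieties. We use the same words for bimodules over algebras that
are finite over $U$.

Let $\cD$ be the algebra of differential operators on $G$. For
$\xi\in\fg$, let $\xi^l$ and $\xi^r$ be the derivatives along
$g\mapsto ge^{t\xi}$ and $g\mapsto e^{t\xi}g$. A $\cD$-module is a
$U$-bimodule via $\xi\cdot m=\xi^lm$ and $m\cdot\xi=\xi^rm$. Finitely
generated admissible $\cD$-modules are regular holonomic. The simple
ones are the character sheaves, and the unipotent character sheaves are
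those with integral central characters \cite{Gi,MV}.

For a two-sided ideal $I\subset U$, put $M^I=\{m\in M\mid Im=0\}$.
If $u\in I$, write $\mathrm{Ad}_gu=\sum f_j(g)u_j$ with $u_j\in I$.
In a $\cD$-module we have $u\cdot m=\sum f_j\,(m\cdot u_j)$, and
symmetrically. So there $M^I$ is also $\{m\mid mI=0\}$.

Fix a nilpotent orbit $\Orb\subset\fg^*$. A left $U$-module is
\emph{small} if each element is killed by a two-sided ideal whose
variety lies in $\cl\smallsetminus\Orb$. Small modules are stable under
subquotients, extensions, direct sums, and tensor products with
finite-dimensional modules. A map with small kernel and cokernel is a
\emph{generic isomorphism}. In any category of bimodules or
$\cD$-modules, $\gHom$ denotes morphisms in the Serre quotient by the
objects that are small as left $U$-modules.

If $E_0\subset I$ is a finite-dimensional $G$-stable generating
subspace, there is an exact sequence of left $U$-modules
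\begin{equation}\label{eqn:torsion}
0\to M^I\to M\to\Hom(E_0,M),\qquad m\mapsto(u\mapsto um).
\end{equation}
Hence $M\mapsto M^I$ preserves generic isomorphisms.

\subsection{Quantized covers}
\label{sect:covers}

Let $\tO\to\Orb$ be a finite connected cover and $X=\Spec\C[\tO]$. This
is a normal Poisson variety with symplectic smooth locus. The moment map
$\mu:X\to\fg^*$ is finite, and $X\smallsetminus\tO$ has codimension at
least $2$. We grade $\C[X]$ by $\frac12\Z_{\ge0}$ so that the functions
$\mu_\xi=\langle\mu,\xi\rangle$ have degree $1$.

A \emph{quantization} is a filtered algebra $\cA$ with
$[\cA_{\le i},\cA_{\le j}]\subset\cA_{\le i+j-1}$ and $\gr\cA=\C[X]$ as
Poisson algebras. It comes with a map $U\to\cA$ lifting $\mu^*$, and the
adjoint action integrates to $G$. Let $\Gamma$ be a group of deck
transformations whose action lifts to filtered automorphisms of $\cA$
fixing the image of $U$. Put $I=\ker(U\to\cA)$ and $U_I=U/I$. The ideal
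$I$ is primitive, with variety $\cl$.

\begin{defn}
The pair $(\cA,\Gamma)$ is \emph{saturated} if
\begin{itemize}
\item[(S1)] $\cA^\Gamma=U_I$, and
\item[(S2)] $R\mapsto(\cA\otimes R)^\Gamma$ is an equivalence from
$\Rep\Gamma$ to the category of Harish-Chandra $U_I$-bimodules modulo
small ones.
\end{itemize}
The \emph{family of $I$} is the set of character sheaves $M$ with
$\Var(M)=\cl$ and $M^I\ne0$.
\end{defn}

Every cover has a canonical quantization, and the resulting ideals $I$
are the \emph{unipotent ideals} of Losev, Mason-Brown and Matvieievskyi.
They are maximal \cite{LMM,MM}. Among the covers giving the same
unipotent ideal there is a largest one. For its canonical quantization
and full deck group, the functor in (S2) is a monoidal equivalence onto
all Harish-Chandra $U_I$-bimodules \cite[\S6.6]{LMM}. Thus every
unipotent ideal comes from a saturated pair. In particular, every
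nilpotent orbit has a saturated pair with $\Gamma=\pi_1(\Orb)$.

As usual, $M(\Gamma)$ is the set of conjugacy classes of pairs
$(x,\sigma)$, where $x\in\Gamma$ and $\sigma$ is an irreducible
representation of the centralizer $\Gamma^x$.

\subsection{The $\cD$-module of twisted traces}

For a Harish-Chandra $\cA$-bimodule $B$, let $K(B)=\C[G]\otimes B$ be the
space of regular maps $F:G\to B$. It is the $\cD$-module induced from
the left $U$-module $B$, so that
\[
\xi\cdot F=\xi^lF+\xi F,\qquad F\cdot\xi=\xi^rF+g^{-1}(\xi)F.
\]
Here $g$ is the variable on $G$, and products on the right-hand sides
are pointwise. The operators $F\mapsto g^{-1}(c)F$ and $F\mapsto Fc$,
for $c\in\cA$, commute with $\cD$ and make $K(B)$ an $\cA$-bimodule. Put
\[
\cT(B)=\HH_0(\cA,K(B))=K(B)/\spn\{g^{-1}(c)F-Fc\}.
\]
On $\cT(B)$ the adjoint action of $\xi$ is
$F\mapsto(\xi^l-\xi^r)F+[\xi,F]$. As a left $U$-module, $K(B)$ is a sum
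of modules $E\otimes B$ with $\dim E<\infty$. So $\cT(B)$ is a finitely
generated admissible $\cD$-module with variety contained in $\Var(B)$.

For $x\in\Gamma$, let $\cA_x$ be $\cA$ with its right action twisted by
$x$, and put
\[
\cT_x=\cT(\cA_x)=\frac{\C[G]\otimes\cA}
{\C[G]\cdot\{ab-b\cdot gx(a)\mid a,b\in\cA\}}.
\]
Each $\gamma\in\Gamma$ gives an isomorphism
$\cT_x\to\cT_{\gamma x\gamma^{-1}}$. We may therefore define
\[
\cT_{x,\sigma}=\Hom_{\Gamma^x}(\sigma,\cT_x)
\qquad\text{for $(x,\sigma)\in M(\Gamma)$.}
\]

\subsection{Germs and the Springer correspondence}
\label{sect:germs}

Let $s\in G$ have maximal ideal $\fm$. We use the coordinate $y\in\fg$
given by $g=se^y$. Filter $\cD$ by
$V_k\cD=\sum_{j\ge0}\fm^jU_{\le k+j}$, with $U$ generated by the
$\xi^l$. Then $\gr\cD$ is the Weyl algebra in $y$ and $\partial_y$. The
Fourier transform identifies it with $\cD(\fg^*)$, where $\partial_\xi$
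is the linear function $\xi$.

For a holonomic module $M$ with a good $V$-filtration, $\gr M$ is
holonomic. Its class $\Phi_s(M)$ in the Grothendieck group of holonomic
$\cD(\fg^*)$-modules is independent of the filtration and additive in
$M$. For regular $M$, it is the class of the Fourier transform of the
Verdier specialization at $s$ \cite{Ka}. If $M$ is generated by a
Harish-Chandra bimodule $B$, we can take $\gr M$ to be a quotient of
$\cD(\fg^*)\otimes_{\C[\fg^*]}\gr B$. Hence $\Phi_s(M)$ is supported in
$\Var(M)$.

Let $\nu$ be the Springer correspondence, normalized so that the trivial
representation goes to the regular orbit. Its values are pairs
$(C,\rho)$, with $\rho$ a representation of the component group $A(C)$.
For $\chi\in\Irr(W)$, let $\bA_\chi$ be the minimal extension of the
local system $\chi\otimes\mathrm{sgn}$ on the regular semisimple set of
$G$. These are the unipotent character sheaves with full support. The
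exponential map identifies the Grothendieck--Springer maps of $G$ and
$\fg$ near the origin, so \cite{HK} gives
\begin{equation}\label{eqn:springer}
\Phi_1(\bA_\chi)=\IC(\nu(\chi)).
\end{equation}
For any other unipotent character sheaf $M$, the specialization has
proper support, so no $\IC(\nu(\chi))$ occurs in $\Phi_1(M)$.

Suppose $\Orb$ is special, with two-sided cell $\bc$. Then
$\Var(\bA_\chi)=\cl$ exactly when $\chi\in\Irr(W)_\bc$ \cite{MV,BFO}.
The \emph{special piece} $P_\bc$ is obtained from $\cl$ by removing the
closures of the smaller special orbits. For $C\subset P_\bc$, we have
$\nu^{-1}(C,1)\in\Irr(W)_\bc$ \cite{Lnotes}. The \emph{Lusztig cover} of
$\Orb$ is the Galois cover whose group is the canonical quotient
$\Ab(\Orb)$. The variety $P_\bc$ is normal. Its slice at the minimal
orbit is the quotient of a vector space by a finite group, and this
group injects into $\Ab(\Orb)$; see \cite{KP,FJLS} and
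\cite[\S1]{JLSY}. Therefore the affinization $X$ of the Lusztig cover is
smooth over $P_\bc$, and $\Ab(\Orb)$ is transitive on the fibres of $\mu$
there.

\subsection{Statement of the main results}

We write $\mu_+Z$ for the $\cD$-module direct image of the structure
sheaf of a smooth subvariety $Z\subset X$.

\begin{thm}\label{thm:main}
Let $(\cA,\Gamma)$ be a saturated pair.
\begin{enumerate}
\item Each $\cT_{x,\sigma}$ has exactly one composition factor
$\bA_{x,\sigma}$ that is not small. If $I$ is maximal, it is the unique
simple quotient of $\cT_{x,\sigma}$.
\item The map $(x,\sigma)\mapsto\bA_{x,\sigma}$ is a bijection from
$M(\Gamma)$ to the family of $I$.
\item For every semisimple $s\in G$, the classes $\Phi_s(\cT_{x,\sigma})$
and $\Phi_s(\bA_{x,\sigma})$ are supported on the image $\mu(X^{sx})$ of
the fixed locus of $sx$.
\item On the complement of $\mu(X^{sx}\cap X_{\mathrm{sing}})$ in
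$\fg^*$, we have
\begin{equation}\label{eqn:fixed}
\Phi_s(\cT_{x,\sigma})=\Hom_{\Gamma^x}(\sigma,\mu_+X^{sx}).
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:unip}
Let $G$ be simple, and let $\Orb$ be a special orbit other than
$A_4+A_1$ in $E_7$ and $A_4+A_1$, $A_4+2A_1$, $E_6(a_1)+A_1$ in $E_8$.
Let $\bc$ be its two-sided cell, and put $\Gamma=\Ab(\Orb)$.
\begin{enumerate}
\item The Lusztig cover has a saturated pair $(\cA,\Gamma)$ for which the
$\bA_{x,\sigma}$ are precisely the unipotent character sheaves with
variety $\cl$. Over $P_\bc$, formula~\eqref{eqn:fixed} holds with
$\bA_{x,\sigma}$ in place of $\cT_{x,\sigma}$.
\end{enumerate}
Define $\kappa_\cA:\Irr(W)_\bc\hookrightarrow M(\Gamma)$ by
$\bA_\chi\simeq\bA_{\kappa_\cA(\chi)}$.
\begin{enumerate}
\setcounter{enumi}{1}
\item If $\chi\in\Irr(W)_\bc$ has $\kappa_\cA(\chi)=(x,\sigma)$ and
$\nu(\chi)=(C,\rho)$, then $x$ fixes a point of $X$ lying over $C$.
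\item Let $C\subset P_\bc$, let $p\in\mu^{-1}(C)$, and let
$H\subset\Gamma$ be its stabilizer. Up to conjugacy in $H$, there is a
unique $x\in H$ such that $Gp$ is open in $X^x$. Its class in $\Gamma$
determines $C$. The group $H^x$ is normal in $\Gamma^x$, and monodromy
gives a surjection $A(C)\to\Ib=\Gamma^x/H^x$.
\item With $C$ and $x$ as in \textup{(3)}, let $\nu(\chi)=(C,\rho)$. Then
$\chi\in\Irr(W)_\bc$ if and only if $\rho$ factors through $\Ib$, and in
that case $\kappa_\cA(\chi)=(x,\rho)$.
\end{enumerate}
\end{thm}

\begin{rmks}
\begin{enumerate}
\item Parts (3) and (4) of Theorem~\ref{thm:unip} are the geometric form
of the compatibility in \cite{AS}. Part (2) also concerns the
representations whose Springer support lies outside $P_\bc$, which are
not treated there.
\item Small constituents are invisible over $\Orb$. So for any saturated
pair, \eqref{eqn:fixed} computes $\Phi_s(\bA_{x,\sigma})$ over $\Orb$.
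Since $\Gamma$ acts freely on $\tO$, this restriction is nonzero exactly
when $sx$ has a fixed point in $\tO$.
\item For $\Orb=G_2(a_1)$, the variety $X$ is the closure of the minimal
orbit of $\mathfrak{so}_8$, the algebra $\cA$ is the quotient by the
Joseph ideal, and $\Gamma=S_3$ acts by triality. We obtain eight
character sheaves of $G_2$, four of them cuspidal.
\end{enumerate}
\end{rmks}

\section{The proof: Outline}
\label{sect:outline}

Here we state the intermediate results and deduce the theorems from
them. In the first four, $(\cA,\Gamma)$ is a saturated pair. The functor
$\Ind B=\cD\otimes_{U\otimes U^{\mathrm{op}}}B$ is left adjoint to the
forgetful functor from admissible $\cD$-modules to admissible bimodules.

\begin{prop}\label{prop:ind}
The functor $\Ind$ preserves generic isomorphisms. The maps
$\cA\to\cT_x$ given by constant functions induce a generic isomorphism
$\Ind\cA\to\bigoplus_{x\in\Gamma}\cT_x$.
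\end{prop}

\begin{prop}\label{prop:torsion}
The map $\cA\to\cT_x^I$ is a generic isomorphism.
\end{prop}

\begin{prop}\label{prop:detect}
Let $M$ be an admissible $\cD$-module with variety $\cl$. Suppose either
that $M$ is a subquotient of some $\cT_x$, or that $I$ has integral
central character and $M$ is a unipotent character sheaf. Then $M^I$ is
not small.
\end{prop}

\begin{prop}\label{prop:germ}
Let $s$ be semisimple. There is a $\Gamma^x$-stable good $V$-filtration
of $\cT_x$, with a $\Gamma^x$-stable refinement indexed by $\frac12\Z$,
such that the refined $\gr\cT_x$ is supported on $\mu(X^{sx})$ and is
equivariantly isomorphic to $\mu_+X^{sx}$ away from
$\mu(X^{sx}\cap X_{\mathrm{sing}})$.
\end{prop}

\begin{prop}\label{prop:exist}
For $\Orb$ as in Theorem~\ref{thm:unip}, the Lusztig cover has a
saturated pair $(\cA,\Ab(\Orb))$ such that $I$ has integral central
character.
\end{prop}

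\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both $\Ind$ and the forgetful functor preserve generic isomorphisms, so
their adjunction descends to the Serre quotients. By
Proposition~\ref{prop:ind},
\begin{equation}\label{eqn:adj}
\bigoplus_{x'\in\Gamma}\gHom_\cD(\cT_{x'},M)
=\gHom(\cA,M)=\gHom(\cA,M^I),
\end{equation}
where the last two spaces consist of $U$-bimodule maps. By (S2), the
last is nonzero whenever $M^I$ is not small.

Take $M=\cT_x$. By Proposition~\ref{prop:torsion} and (S2), the last
space is $\C[\Gamma]$. The basis element $\gamma$ corresponds to the
isomorphism $\gamma:\cT_{\gamma^{-1}x\gamma}\to\cT_x$. Hence
$\gHom_\cD(\cT_x,\cT_x)=\C[\Gamma^x]$, and $\gHom_\cD(\cT_{x'},\cT_x)=0$
unless $x'$ is conjugate to $x$. For $m,m'\in M(\Gamma)$ this gives
\begin{equation}\label{eqn:orth}
\gHom_\cD(\cT_{m'},\cT_m)=
\begin{cases}\C&\text{if $m=m'$,}\\0&\text{otherwise.}\end{cases}
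\end{equation}
In particular $\cT_m$ is not small.

Let $R\subset\cT_m$ be a submodule that is not small. By
Proposition~\ref{prop:detect} and \eqref{eqn:adj}, there is a nonzero
morphism $\cT_{m'}\to R$ in the quotient category. Its composite with
the inclusion is an isomorphism by \eqref{eqn:orth}, so $\cT_m/R$ is
small. Thus $\cT_m$ has exactly one composition factor $\bA_m$ that is
not small.

The $\bA_m$ are distinct by \eqref{eqn:orth}, and they belong to the
family of $I$ by Proposition~\ref{prop:detect}. Conversely, let $M$
belong to that family. A small $U$-submodule $S$ generates a small
$\cD$-submodule, namely the image of $\C[G]\otimes S$. As $M$ is simple
and not small, $M^I\ne0$ cannot be small. By \eqref{eqn:adj}, $M$ is one
of the $\bA_m$.

The module $\cT_m$ is generated by elements killed by $I$. If $I$ is
maximal, a small module contains no such element other than $0$. So
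$\cT_m$ has no nonzero small quotient, and $\bA_m$ is its unique simple
quotient. This proves (1) and (2). Parts (3) and (4) follow from
Proposition~\ref{prop:germ} and the additivity of $\Phi_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unip}]
Take the pair given by Proposition~\ref{prop:exist}. All constituents of
$\cT_x$ have integral central characters, so they are unipotent. By
Proposition~\ref{prop:detect}, the family of $I$ contains every
unipotent character sheaf with variety $\cl$. The variety of a primitive
ideal with integral central character is the closure of a special orbit
\cite{BV1}. Hence the varieties of the small constituents of $\cT_x$ do
not meet $P_\bc$. This proves (1). Part (2) follows from
Theorem~\ref{thm:main}(3) and \eqref{eqn:springer}.

For $e\in C\subset P_\bc$ and $x\in\Gamma$, put
\[
S(x,C)=\{p\in\mu^{-1}(e)\cap X^x\mid Gp\text{ is open in }X^x\}.
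\]
This set has commuting actions of $\Gamma^x$ and $A(C)$. Over $P_\bc$,
each component of $X^x$ is smooth, has a dense $G$-orbit, and is finite
over its image. So its direct image is a minimal extension from a single
orbit. By (1), we have over $P_\bc$
\begin{equation}\label{eqn:piece}
\Phi_1(\bA_{x,\sigma})=\sum_{C\subset P_\bc}
\IC\bigl(C,\Hom_{\Gamma^x}(\sigma,\C[S(x,C)])\bigr).
\end{equation}

Fix $C$. By Section~\ref{sect:germs}, $\IC(C,1)$ occurs exactly once in
the sum of the left-hand sides over $M(\Gamma)$. Hence $S=S(x,C)$ is
nonempty for exactly one conjugacy class of elements $x$. For such an
$x$, the permutation representation $\C[S/A(C)]$ of $\Gamma^x$ is
irreducible, so $A(C)$ is transitive on $S$.

Moreover, $\IC(C,1)$ occurs in $\Phi_1(\bA_{x,1})$, which is therefore
irreducible by \eqref{eqn:springer}. It follows that $\Gamma^x$ is
transitive on $S$, and that $S(x,C')$ is empty for $C'\ne C$. The first
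fact gives the uniqueness of $x$ up to conjugacy in $H$. The second shows
that the class of $x$ determines $C$.

Since the two transitive actions on $S$ commute, the stabilizer $H^x$
acts trivially on $S$ and is normal in $\Gamma^x$. Thus $S$ is an
$\Ib$-torsor, and $A(C)$ maps onto its automorphism group $\Ib$. This
proves (3). The centre of $G$ acts trivially on $X$, so $\Ib$ is a
quotient of an adjoint component group, and its representations are
self-dual. Now \eqref{eqn:piece} says that, over $P_\bc$, the class
$\Phi_1(\bA_{x,\sigma})$ is $\IC(C,\sigma)$ if $\sigma$ factors through
$\Ib$, and is zero otherwise. Comparison with \eqref{eqn:springer} gives
(4).
\end{proof}

\section{The proof: Harish-Chandra bimodules}
\label{sect:bimod}

Throughout, $E$ denotes a finite-dimensional $G$-module. We view
$E\otimes\cA$ as a $(U,\cA)$-bimodule, with $U$ acting diagonally.

\begin{lem}\label{lem:basic}
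Assume only \textup{(S1)}.
\begin{enumerate}
\item The module $E\otimes\cA$ has no nonzero small submodule, and every
proper quotient of the $(U,\cA)$-bimodule $\cA$ is small.
\item The map $\cA\otimes_{U_I}\cA\to\bigoplus_{x\in\Gamma}\cA_x$,
$a\otimes b\mapsto(a\,x(b))_x$, is a generic isomorphism.
\item For $(U,\cA)$-bimodules, $\gHom(\cA,E\otimes\cA)=(E\otimes\cA)^G$.
\item If $N$ and $N'$ are Harish-Chandra $(U,\cA)$- and
$(\cA,U)$-bimodules, then $\Tor^\cA_i(N,N')$ is small for $i>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The algebra $\cA$ is a domain, so it has no nonzero small submodule.
The same follows for $E\otimes\cA$ by adjunction. If $J\subset\cA$ is a
nonzero sub-bimodule, then $\gr J$ is a nonzero $G$-stable ideal, and its
zero set misses $\tO$.

(2) The associated graded of the source is a quotient of
$\C[X]\otimes_{\C[X]^\Gamma}\C[X]$. Since $\Gamma$ acts freely on $\tO$,
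this ring maps isomorphically to $\bigoplus_x\C[X]$ over $\Orb$. So the
associated graded of our map is an isomorphism over $\Orb$.

(3) By (1), a morphism in the quotient category is a bimodule map
$J\to E\otimes\cA$ with $\cA/J$ small. The support of $\gr(\cA/J)$ has
codimension at least $2$ in the normal variety $X$. Hence
$\Ext^i_{\C[X]}(\gr(\cA/J),\C[X])$ vanishes for $i\le1$, and so does
$\Ext^i_\cA(\cA/J,\cA)$. The map thus extends uniquely to a right
$\cA$-linear map on $\cA$, which is left $U$-linear by uniqueness. Such
maps correspond to invariant vectors.

(4) Give $N$ and $N'$ good $G$-stable filtrations. Choose a filtered
resolution of $N$ by bimodules $E_i\otimes\cA$ whose associated graded
resolves $\gr N$. The complex $E_\bullet\otimes N'$ shows that
$\gr\Tor_i^\cA(N,N')$ is a subquotient of
$\Tor_i^{\C[X]}(\gr N,\gr N')$. Equivariant coherent sheaves are locally
free on $\tO$, so the latter vanishes there.
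\end{proof}

\begin{lem}\label{lem:eval}
For a saturated pair, the evaluation map
$(E\otimes\cA)^G\otimes\cA\to(E\otimes\cA)^I$ is a generic isomorphism.
\end{lem}

\begin{proof}
We work modulo small objects. The $(U_I,\cA)$-bimodule
$N=(E\otimes\cA)^I$ is a quotient of $N\otimes_{U_I}\cA$. By (S2), $N$ is
a summand of some $\cA^n$ as a $U_I$-bimodule. The functor
$-\otimes_{U_I}\cA$ preserves generic isomorphisms, because
$\Tor_i^{U_I}(B,\cA)$ is killed by the left annihilator of $B$. Also
$\cA_x\simeq\cA$ as $(U_I,\cA)$-bimodules. So Lemma~\ref{lem:basic}(2)
shows that $N$ is a quotient of a sum of copies of $\cA$. By
Lemma~\ref{lem:basic}(1) and (3), $\cA$ is simple with endomorphism ring
$\C$. Therefore $N=\gHom(\cA,N)\otimes\cA$, and
$\gHom(\cA,N)=(E\otimes\cA)^G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ind}]
The $\cD$-module $K(B)$ is defined for any $U$-bimodule $B$, and is exact
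in $B$. We have $\Ind B=H_0(\fg,K(B))$, where $\xi$ acts by the
$\cD$-linear operator $F\mapsto g^{-1}(\xi)F-F\xi$. If $B$ is small, then
so are all $H_i(\fg,K(B))$, being subquotients of sums of copies of
$K(B)$. The long exact sequence shows that $\Ind$ preserves generic
isomorphisms. The same argument with the Hochschild complex applies to
the functor $\cT$.

The map $F\mapsto F\otimes1$ is an isomorphism
$\Ind\cA\to\cT(\cA\otimes_{U_I}\cA)$, with inverse
$F\otimes a\mapsto g^{-1}(a)F$. Now apply $\cT$ to
Lemma~\ref{lem:basic}(2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
Let $\cK$ be the category of vector spaces with two commuting structures:
that of an admissible $(U,\cA)$-bimodule, and that of an admissible
$(\cA,U)$-bimodule. A finitely generated object is a Harish-Chandra
bimodule for $\fg\times\fg$, so it has finite length. The simple objects
are outer tensor products $N\boxtimes N'$.

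For $Y\in\cK$, the two actions of $\cA$ define $\HH_i(\cA,Y)$, and
$\HH_i(\cA,N\boxtimes N')=\Tor_i^\cA(N,N')$. By
Lemma~\ref{lem:basic}(4), d\'evissage, and passage to direct limits,
$\HH_i(\cA,Y)$ is small for all $i>0$. If $Y$ is small, it is also small
for $i=0$. Thus $\HH_0(\cA,-)$ is exact on $\cK$ modulo small objects.

The module $K=K(\cA_x)$ belongs to $\cK$. Its first structure consists
of the left action of $U$ and the operators $F\mapsto F\,x(c)$. The
corresponding adjoint action integrates to $(hF)(g)=h(F(gh))$. Its second
structure consists of the operators $F\mapsto g^{-1}(c)F$ and the right
action of $U$. That adjoint action integrates to $(hF)(g)=F(h^{-1}g)$.

For $M=K$, the sequence \eqref{eqn:torsion} lies in $\cK$, and
$\HH_0(\cA,-)$ commutes with $\Hom(E_0,-)$. Therefore
\[
\HH_0(\cA,K^I)\to\cT_x^I
\]
is a generic isomorphism.

For the first structure, $K$ is a direct sum of bimodules isomorphic to
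$E\otimes\cA$, and its invariants are the functions $g\mapsto g^{-1}(c)$
with $c\in\cA$. By Lemma~\ref{lem:eval}, the map
\[
\cA\boxtimes\cA\to K^I,\qquad a\boxtimes c\mapsto g^{-1}(c)\,x(a),
\]
is a generic isomorphism in $\cK$. Finally,
$\HH_0(\cA,\cA\boxtimes\cA)=\cA$, and the resulting map to $\cT_x$ sends
$a$ to the constant function $x(a)$. As $x$ is an automorphism of the
$U$-bimodule $\cA$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:detect}]
The largest small $U$-submodule of $M$ is a $\cD$-submodule, and we may
divide by it. Choose a simple sub-bimodule $B\subset M$. Its left
annihilator $I'$ is a primitive ideal with variety $\cl$.

We claim that some simple Harish-Chandra bimodule $N$ has left
annihilator $I'$ and right annihilator $I$. In the integral case this
holds for any two primitive ideals with the same variety, since they lie
in the same two-sided cell \cite{BV1,LO}. If $M$ is a subquotient of
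$\cT_x$, then the left module $B$ is a subquotient of some
$E\otimes\cA$. So $I'$ contains the left annihilator of $E\otimes U_I$.
Being prime, it contains the left annihilator of some composition factor
$N$ of this bimodule. A proper inclusion of prime ideals lowers the
dimension of the variety, and $\Var(N)\subset\cl$. Hence the annihilators
of $N$ are $I'$ and $I$, as claimed.

The torsion submodule of $N$ over the prime noetherian ring $U/I'$ is a
sub-bimodule. It is proper, because $N$ is faithful on the left and
finitely generated on the right. So $N$ is torsion-free, and by Goldie's
theory it embeds in a free left $U/I'$-module of finite rank. Acting on
right generators of $B$ embeds $U/I'$ in a power of $B$. Thus $N$ embeds
in some $M^n$ as a left module.

Choose a surjection $E\otimes U_I\to N$. By adjunction we get a map
$U_I\to E^*\otimes M^n$. Its image $R$ is not small, since $E\otimes R$
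maps onto $N$. Now $E^*\otimes\C[G]$ has a $\C[G]$-basis of invariant
elements, namely the functions $g\mapsto g^{-1}v$ for $v$ in a basis of
$E^*$. Since $M$ is a $\cD$-module, it follows that
$E^*\otimes M\simeq M^{\dim E}$ as left $U$-modules. So $R$ embeds in a
power of $M^I$, which is therefore not small.
\end{proof}

\section{The proof: Fixed points}
\label{sect:fixed}

In this section we prove Proposition~\ref{prop:germ}. Put $\gamma=sx$.
It acts semisimply on each $\cA_{\le k}$. Filter $K=K(\cA_x)$ by
\[
V_kK=\sum_{j\ge0}\fm^j\otimes\cA_{\le k+j},\qquad k\in\tfrac12\Z.
\]
Since $\mu$ is finite, the terms with $k\in\Z$ form a good
$V$-filtration. We have
\[
\gr K=\C[y]\otimes\C[X]=\cD(\fg^*)\otimes_{\C[\fg^*]}\C[X],
\]
where $\xi\in\fg$ acts by $\partial_\xi+\mu_\xi$. Give $\cT_x$ the
quotient filtration. In the coordinate $g=se^y$, the kernel of
$K\to\cT_x$ is spanned by the elements
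\begin{equation}\label{eqn:rel}
e^{-\operatorname{ad}y}(a)\,F-F\,\gamma(a),\qquad a\in\cA,\ F\in K.
\end{equation}
We first compute the symbols of these relations. We then show that over
the smooth locus they account for all relations in $\gr\cT_x$.

\subsection{The classical relations}

Take $F=b\in\cA$, and let $a$ be an eigenvector of $\gamma$. We use the
same letters for their symbols. If the eigenvalue is $\lambda\ne1$, then
\eqref{eqn:rel} has symbol $(1-\lambda)ab$. These symbols span the ideal
of the fixed scheme $X^\gamma$. If $\lambda=1$, then \eqref{eqn:rel} has
filtration degree at most $\deg a+\deg b-1$, and its symbol in that
degree is
\[
\{a,b\}+\{a,\mu_y\}b=e^{-\mu_y}\{a,be^{\mu_y}\}.
\]
Thus $\gr\cT_x$ is a quotient of
\[
N=\frac{\C[y]\otimes\C[X^\gamma]}
{\C[y]\cdot\bigl\{e^{-\mu_y}\{a,be^{\mu_y}\}\bigm|
a\in\C[X]^\gamma,\ b\in\C[X]\bigr\}}.
\]
This gives the assertion about supports.

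Let $\Omega=\fg^*\smallsetminus\mu(X^\gamma\cap X_{\mathrm{sing}})$ and
$Z=X^\gamma\cap\mu^{-1}(\Omega)$. Then $Z$ is smooth and symplectic, and
every function on $X^\gamma$ lifts to $\C[X]^\gamma$. Let $\omega$ be the
Liouville volume form on $Z$, and $H_a$ the Hamiltonian vector field of
$a$. We have
$\{a,be^{\mu_y}\}\,\omega=d(be^{\mu_y}\iota_{H_a}\omega)$, and the $H_a$
generate the tangent sheaf. Hence
\[
N|_\Omega=\operatorname{coker}\bigl(d+d\mu_y\wedge{}:
\mu_*\Omega_Z^{\mathrm{top}-1}[y]\to\mu_*\Omega_Z^{\mathrm{top}}[y]\bigr)
=\mu_+Z.
\]
This identification is $\Gamma^x$-equivariant, as $\omega$ is invariant.

For $p\in Z$, choose formal Darboux coordinates $z_i$ on $Z$ at $p$, and
put
\[
N_p=e^{\mu_y}\C[[z]][y]\Big/
\sum_i\partial_{z_i}\bigl(e^{\mu_y}\C[[z]][y]\bigr).
\]
Since $\mu$ is finite, the base change of $N$ to the completed local ring
at $e\in\Omega$ is the sum of the $N_p$ with $\mu(p)=e$. Completion is
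faithfully flat. So $N\to\gr\cT_x$ is an isomorphism over $\Omega$ once
we prove the following statement.

\begin{lem}\label{lem:symbol}
If $F\in V_kK$ maps to zero in $\cT_x$, then its symbol in $\gr_kK$ maps
to zero in $N_p$ for every $p\in Z$.
\end{lem}

\subsection{A local trace}

The proof uses the twisted trace on a Weyl algebra (see
\cite{AFLS,Fe}), with integration over the fixed locus replaced by
passage to $N_p$.

Let $T=T_pX$, let $R=\C[[T]]$ be the ring of formal functions on $T$, and
put $\hbar=t^2$. Complete the Rees algebra $\bigoplus_k\hbar^k\cA_{\le k}$
at $p$ and $t=0$. By the equivariant formal Darboux theorem, the result
is $\gamma$-equivariantly isomorphic to $R[[t]]$ with the Moyal product,
which is given on linear forms $u,w$ by
\[
e^u*e^w=e^{\hbar\{u,w\}/2}e^{u+w}.
\]
We obtain a $\gamma$-equivariant algebra map $a\mapsto\hat a$ from $\cA$
to $R((t))$. Extend it to $K$ by sending $f\otimes a$ to
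$f(se^{\hbar y})\,\hat a$. If $F\in V_kK$, then $\hbar^k\hat F$ lies in
$R[y][[t]]$, and its reduction modulo $t$ is the symbol of $F$.

Let $\cE=e^{\mu_y}R[y][[t]]\subset R[[y,t]]$, where the exponential is
the commutative one. At each order in $t$ the Moyal product is
bidifferential, so $\cE$ is a bimodule over $R[y][[t]]$. Put
\[
\be=\exp_*(\hbar\hat y)\in R[[y,t]].
\]
Then $\be\in\cE$ and $\be\equiv e^{\mu_y}\pmod t$. Indeed,
$\hbar\hat y\equiv\mu_y\pmod t$. So if we write
$\exp_*(r\hbar\hat y)=e^{r\mu_y}P_r$, we get $dP_r/dr=tD_rP_r$ and
$P_0=1$, where each $t$-coefficient of $D_r$ is a differential operator
depending polynomially on $r$ and $y$. Solving order by order in $t$
gives $P_r\in1+tR[r,y][[t]]$.

Write $T=T^\gamma\oplus T'$ with $1-\gamma$ invertible on $T'$, and
decompose linear forms accordingly as $u=u^0+u'$. Define a
$\gamma$-invariant quadratic form by
\[
Q(u')=-\tfrac14\{(1+\gamma)(1-\gamma)^{-1}u',u'\}.
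\]
Let $\Delta$ be the constant coefficient operator with
$\Delta e^u=Q(u')e^u$, and put
\[
\Tr:\cE\to N_p[[t]],\qquad
\Tr(\phi)=\text{the class of }(e^{\hbar\Delta}\phi)|_{T^\gamma}.
\]
We claim that
\begin{equation}\label{eqn:trace}
\Tr(a*\phi)=\Tr(\phi*\gamma(a))\qquad\text{for $a\in R[[t]]$,
$\phi\in\cE$.}
\end{equation}
Before passing to classes, the difference of the two sides is a constant
coefficient bidifferential expression in $(a,\phi)$, restricted to
$T^\gamma$. Its symbol is
\[
\exp\hbar\bigl(\tfrac12\{u,w\}+Q(u'+w')\bigr)
-\exp\hbar\bigl(\tfrac12\{w,\gamma u\}+Q(\gamma u'+w')\bigr).
\]
The definition of $Q$ gives
$Q(u'+w')-Q(\gamma u'+w')=-\frac12\{(1+\gamma)u',w'\}$. So the symbol
vanishes when $u^0+w^0=0$. Each of its $\hbar$-coefficients therefore
lies in the ideal generated by the coordinates of $u^0+w^0$. In other
words, the difference is a sum of total derivatives along $T^\gamma$ at
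each order, and \eqref{eqn:trace} follows.

\begin{proof}[Proof of Lemma~\ref{lem:symbol}]
Extend $\Tr$ to a map $\cE[t^{-1}]\to N_p((t))$. If $F'$ is the element
\eqref{eqn:rel}, then
$\hat F'=\be^{-1}*\hat a*\be*\hat F-\hat F*\gamma(\hat a)$. Hence
\[
\be*\hat F'=\hat a*(\be*\hat F)-(\be*\hat F)*\gamma(\hat a),
\]
and this is killed by $\Tr$. So for $F$ as in the lemma,
$\Tr(\be*\hbar^k\hat F)=0$ in $N_p[[t]]$. The constant term of this
series is the image in $N_p$ of the symbol of $F$.
\end{proof}

This completes the proof of Proposition~\ref{prop:germ}.

\section{The proof: Integral quantizations}
\label{sect:exist}

It remains to prove Proposition~\ref{prop:exist}. Losev \cite{Lo2}
constructed integral quantizations of $\C[\Orb]$ itself, also with four
exceptions. We need quantizations of the cover that carry an action of
the deck group.

We use the following result of Losev \cite{Lo1} and Losev--Ostrik
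\cite{LO}. Let $I$ be a primitive ideal with integral central character
and variety $\cl$. Let $Y$ be the set of simple finite-dimensional
modules lying over $I$ for the $W$-algebra of $\Orb$. Then $\Ab(\Orb)$
acts transitively on $Y$. Losev's restriction functor $B\mapsto B_\dagger$
identifies Harish-Chandra $U_I$-bimodules modulo small ones with the
category of (possibly twisted) $\Ab(\Orb)$-equivariant sheaves on
$Y\times Y$. This is a fusion category of Frobenius--Perron dimension
$|\Ab(\Orb)|$. If $Y$ consists of a single one-dimensional module, it is
the subcategory $\Rep\Ab(\Orb)$ of $\Rep A(\Orb)$.

\begin{lem}\label{lem:count}
Suppose $(\cA,\Gamma)$ satisfies \textup{(S1)} and $I$ has integral
central character. Then $|\Gamma|\le|\Ab(\Orb)|$, with equality if and
only if the pair is saturated. In that case $\tO$ is the Lusztig cover
and $\Gamma$ is its deck group.
\end{lem}

\begin{proof}
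By Lemma~\ref{lem:basic}(2), the functor in (S2) is monoidal. By
adjunction and Lemma~\ref{lem:basic}(2) and (3), the endomorphism ring of
the $U_I$-bimodule $\cA$ modulo small objects is $\C[\Gamma]$. So the
functor is also fully faithful. Comparing Frobenius--Perron dimensions
gives the first assertion.

For $e\in\Orb$, the algebra $\cA_\dagger$ is the algebra of functions on
$\mu^{-1}(e)$. So $Y=\mu^{-1}(e)/\Gamma$, its members are
one-dimensional, and $\cA_\dagger$ is supported on the diagonal of
$Y\times Y$. If the pair is saturated, every object is supported there,
so $Y$ is a point. Then $\tO\to\Orb$ is Galois with group $\Gamma$, and
$\Rep\Gamma=\Rep\Ab(\Orb)$ inside $\Rep A(\Orb)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Write $\Orb=d(\Orb^\vee)$, where $d$ is Barbasch--Vogan duality and
$\Orb^\vee$ is special. Then $|\Ab(\Orb)|=|\Ab(\Orb^\vee)|$.

Suppose first that $\Orb^\vee$ is even. The special unipotent ideal
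attached to it in \cite{BV2} has integral central character and variety
$\cl$. It is a unipotent ideal \cite{LMM}, so it comes from a saturated
pair, and Lemma~\ref{lem:count} applies.

Suppose next that $\Orb^\vee$ contains an even orbit $\Orb_L^\vee$ of a
Levi subalgebra, with
\begin{equation}\label{eqn:levi}
|\Ab(\Orb_L^\vee)|\ge|\Ab(\Orb^\vee)|.
\end{equation}
Let $(\cA_L,\Gamma)$ be the pair just obtained for the derived group of
the corresponding Levi subgroup $L\subset G$, with variety $X_L$. Choose
a parabolic subgroup $P$ with Levi factor $L$. Extend the dominant
central character of $\cA_L$ to a dominant integral weight $\lambda$ of
$G$.

Parabolic induction of quantizations \cite{LMM} gives a sheaf of algebras
on $G/P$ that quantizes $G\times^P(X_L\times\mathfrak p^\perp)$ and has
central character $\lambda$. Its algebra of global sections $\cA$
quantizes the functions on the open $G$-orbit. That orbit covers the
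orbit induced from $d(\Orb_L^\vee)$, which is $\Orb$ \cite{BV2}. The
group $\Gamma$ acts on the sheaf. By (S1) for $L$, the invariant subsheaf
is a quotient of the direct image of $\cD^\lambda_{G/B}$. Since
$\lambda$ is dominant, global sections are exact on modules over this
direct image, by the Beilinson--Bernstein theorem. Hence
$U\to\cA^\Gamma$ is onto. By \eqref{eqn:levi} and Lemma~\ref{lem:count},
$(\cA,\Gamma)$ is the required pair.

Finally, we exhibit $\Orb_L^\vee$. If $\Ab(\Orb^\vee)$ is trivial, take
the Bala--Carter Levi subalgebra. In the classical types, delete from the
partition of $\Orb^\vee$ all parts of the parity that must occur with
even multiplicity, and put each deleted pair $(a,a)$ in a factor
$\mathfrak{gl}_a$ as its regular orbit. The resulting orbit is even. The
remaining parts and the parities of their heights are unchanged, and
these determine $|\Ab|$ \cite[\S5]{Som}.

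In the exceptional types, the tables in \cite{Ca,Som} list the special
orbits that are not even and have $\Ab\ne1$. Apart from four, they are
covered by the following choices.
\[
\begin{array}{c|c|c|c|c}
\text{type}&\Orb^\vee&\text{Levi}&\Orb_L^\vee&\Ab\\ \hline
F_4&\tilde A_1&B_2&(3,1,1)&S_2\\
E_7,E_8&A_2+A_1&D_4+A_1&(3,3,1,1)\times(2)&S_2\\
E_7&D_4(a_1)+A_1&D_5+A_1&(5,3,1,1)\times(2)&S_2\\
E_7,E_8&D_5(a_1)&D_6&(7,3,1,1)&S_2\\
E_8&D_4(a_1)+A_1&E_6+A_1&D_4(a_1)\times(2)&S_3\\
E_8&A_4+2A_1&D_7&(5,5,3,1)&S_2\\
E_8&D_6(a_1)&D_7&(9,3,1,1)&S_2\\
E_8&E_7(a_3)&E_7&E_7(a_3)&S_2
\end{array}
\]
The other four are $A_4+A_1$ in $E_7$ and $A_4+A_1$, $E_6(a_1)+A_1$,
$D_7(a_2)$ in $E_8$. Their duals are the orbits excluded in
Theorem~\ref{thm:unip}.
\end{proof}

\end{document}
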